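\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\G{\Gamma}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fsl{\mathfrak{sl}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}

\title[Homology cobordism rigidity and fibered knots]{Homology cobordism rigidity of surface bundles\\ and concordance of fibered knots}
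\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed surface bundles over the circle whose fiber has genus at least three and for which every power of the monodromy is irreducible on rational homology. We prove that two such 3-manifolds are topologically homology cobordant only if they are homeomorphic. It follows that a sum of fibered knots with such monodromies is topologically slice only if their zero surgeries cancel in pairs. We also prove that a hyperbolic closed braid in an aspherical surface bundle is determined, among closed braids, by its concordance class.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, oriented 3-manifold that fibers over the circle with connected fiber $\Sigma$ and monodromy $f$, and let $\Delta$ be the characteristic polynomial of $f$ on $H_1(\Sigma;\Q)$. Call a polynomial {\em totally irreducible} if it is irreducible over $\Q$ and no quotient of two distinct roots is a root of unity. Call $M$ {\em admissible} if $\Sigma$ has genus at least three and $\Delta$ is totally irreducible. Admissible bundles are hyperbolic, and they are the generic bundles of their genus (see \cite[Chapter 7]{kowalski}). This paper classifies them up to homology cobordism and applies the method to concordance of knots, both in $S^3$ and in aspherical manifolds.

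In \cite{heck}, P. Heck studied which knots in an aspherical 3-manifold are concordant to a fixed knot. Following J. Levine \cite{levine}, she localized knot groups relative to a fixed quotient group, so that a concordance identifies the two localizations. From this identification she extracted $L^2$-signatures, in the manner of T. Cochran, K. Orr, and P. Teichner \cite{cot}. D. Miller \cite{miller} and R. Stees \cite{stees1, stees2} obtained invariants of Milnor type from the relative nilpotent quotients. These invariants separate many infinite families, but to our knowledge none has been shown to recover the homeomorphism type of a hyperbolic manifold. We ask instead how the two original groups lie inside the nilpotent quotients of the group of a cobordism, relative to the quotient $\Z$. The answer is rigid enough to produce a homeomorphism.

\begin{thrm}\label{cobordism}
Two admissible 3-manifolds are topologically homology cobordant if and only if there is an orientation-preserving homeomorphism between them.
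\end{thrm}

For a knot $K \subset S^3$, write $M_K$ for zero surgery on $K$.

\begin{thrm}\label{knots}
Let $K_1, \ldots, K_n$ be fibered knots in $S^3$ of genus at least three with totally irreducible Alexander polynomials.
\begin{enumerate}
\item[(i)] If $K_1 \# \cdots \# K_n$ is topologically slice, then the summands can be paired so that in each pair the zero surgeries are related by an orientation-reversing homeomorphism that preserves the homology class of the meridian.
\item[(ii)] If $K$ is any fibered knot that is topologically concordant to $K_1$ and has genus at most that of $K_1$, then $M_K \cong M_{K_1}$ as oriented manifolds.
\end{enumerate}
\end{thrm}

In particular, such knots are linearly independent in the topological concordance group whenever their zero surgeries are chiral and pairwise non-homeomorphic. Among such knots the volume of the zero surgery and the dilatation of its monodromy are concordance invariants.

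The closest earlier result is due to K. Miyazaki \cite{miyazaki} and rests on the loop theorem of A. Casson and C. Gordon \cite{cg}. He showed that if a sum of fibered knots with irreducible Alexander polynomials is {\em homotopy ribbon}, then the knots themselves cancel in pairs. Conclusions of this kind about concordance have therefore been conditional on the slice-ribbon conjecture, as in the work of K. Baker \cite{baker} and of T. Abe and K. Tagami \cite{at}. Theorem \ref{knots} assumes nothing about the slice disk. It does not recover all of Miyazaki's conclusion: we identify the zero surgeries rather than the knots, and we do not treat genus two.

Theorems \ref{cobordism} and \ref{knots} are special cases of the following.

\begin{thrm}\label{main}
Let $W$ be a compact, connected, oriented topological 4-manifold whose boundary components $M_1, \ldots, M_n$ are admissible. Suppose that $\phi: \pi_1(W) \to \Z$ restricts to the class of the fibration on each $M_i$, and that the corresponding infinite cyclic cover of $W$ has finite-dimensional rational homology. Then the $M_i$ can be paired so that the two members of each pair are related by an orientation-reversing homeomorphism over $S^1$.
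\end{thrm}

The same method applies to knots in aspherical manifolds. A knot in a surface bundle is a {\em closed braid} if it is transverse to the fibers.

\begin{thrm}\label{braids}
Let $M$ be any closed, oriented, aspherical surface bundle over $S^1$. Let $J$ and $K$ be closed braids in $M$, and suppose that $J$ has hyperbolic exterior. If $K$ is topologically concordant to $J$ in $M \times I$, then an orientation-preserving homeomorphism of $M$ over $S^1$ carries $K$ to $J$. If the fiber has genus at least two, then $K$ is isotopic to $J$.
\end{thrm}

The paper is organized as follows. Section \ref{prelim} fixes notation and recalls duality for infinite cyclic covers. In Section \ref{nilpotent} we show that the Alexander module of an admissible bundle, with nilpotent-by-cyclic coefficients, has a distinguished composition factor, and that this factor determines the rational closure of the image of the fiber group up to conjugacy. Section \ref{characters} reviews character varieties and shows that an isotropic correspondence commuting with a pseudo-Anosov map comes from a homeomorphism. In Section \ref{rigidity} we combine these results to prove the four theorems. Section \ref{large} contains the construction of the distinguished factor.

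\section{Preliminaries}\label{prelim}

Manifolds are oriented and topological, and embeddings are locally flat. A {\em homology cobordism} is a compact cobordism for which the inclusion of each end is an isomorphism on integral homology.

The polynomial $\Delta$ is totally irreducible exactly when no positive power of $f$ preserves a proper nonzero subspace of $H_1(\Sigma;\Q)$. In that case no power of $f$ preserves an essential simple closed curve, so $f$ is pseudo-Anosov. We call an object {\em periodic} under an automorphism if some positive power preserves it.

\begin{defn}
An {\em acyclic filling} of $M_1, \ldots, M_n$ is a pair $(W,\phi)$ as in Theorem \ref{main}. We write $\pi = \pi_1(W)$ and $\G = \Ker \phi$, and $\widetilde{W}$ for the infinite cyclic cover. The fiber of $M_i$ is $\Sigma_i$, with genus $g_i$, fundamental group $\Pi_i$, and monodromy $f_i$. Paths to the base point give homomorphisms $\Pi_i \to \G$.
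\end{defn}

The $m$-fold cyclic cover of $W$ is an acyclic filling of the mapping tori of the $f_i^m$. A relative 3-cycle dual to $\phi$ lifts to $\widetilde{W}$, so
\begin{equation}\label{bounds}
[\Sigma_1] + \cdots + [\Sigma_n] = 0 \in H_2(\G).
\end{equation}

A {\em rational nilpotent group} $N$ is the group of rational points of a unipotent algebraic group over $\Q$. Unless they are images of discrete groups, our subgroups and quotients of $N$ are of the same kind. For any subgroup $S$, the {\em rational closure} $\sqrt{S}$ consists of the elements having a positive power in $S$. The group ring $\C N$ is an Ore domain, and $\cK(N)$ denotes its skew field of fractions.

If $G = N \rtimes \langle t \rangle$, then the skew Laurent ring $\Lambda = \cK(N)[t^{\pm 1}]$ is a principal ideal domain containing $\C G$, with an involution extending $x \mapsto x^{-1}$ on $G$. On $\Lambda$-modules of finite $\cK(N)$-dimension, the functor $\cE^{\vee} = \overline{\Ext^1_{\Lambda}(\cE,\Lambda)}$ is an exact duality that preserves dimension.

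The next proposition is a form of Milnor duality \cite{milnor}; compare \cite[Section 4]{cot}.

\begin{prop}\label{duality}
Let $(W,\phi)$ be an acyclic filling.
\begin{enumerate}
\item For any homomorphism $\pi \to G = N \rtimes \Z$ over $\Z$, each $H_1(M_i;\Lambda)$ is self-dual, and there is an exact sequence
$$0 \to \cI^{\vee} \to \textstyle\bigoplus_i H_1(M_i;\Lambda) \to \cI \to 0.$$
\item Let $V$ be a finite-dimensional complex representation of $\phi^{-1}(m\Z)$, for some $m \geq 1$, on which $\G$ acts unipotently. Let $L(V)$ be the image of $H^1(\G;V)$ in $\bigoplus_i H^1(\Pi_i;V)$. Then $L(V)$ is the annihilator of $L(V^*)$ under the sum of the cup product pairings.
\item Each $H_1(\Sigma_i;\Q) \to H_1(\G;\Q)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A map of free $\C N$-modules is injective if it is injective modulo the augmentation ideal \cite{strebel}. So the rank of a matrix over the skew field of fractions of $\C G$ is at least the rank of its image over $\C(t)$. Since $H_*(W;\C(t)) = 0$, the modules $H_*(W;\Lambda)$ are torsion. Poincar\'e duality and universal coefficients then identify the boundary map $H_2(W,\partial W;\Lambda) \to H_1(\partial W;\Lambda)$ with the dual of $H_1(\partial W;\Lambda) \to H_1(W;\Lambda)$. Take $\cI$ to be the image of the latter map.

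(2) After passing to a cyclic cover we may assume $m=1$. The $\C[t^{\pm1}]$-modules $H_*(W;V[t^{\pm 1}]) = H_*(\widetilde{W};V)$ are finite-dimensional because $V$ is unipotent. The argument of (1) shows that the kernel of $H_1(\partial \widetilde{W};V) \to H_1(\widetilde{W};V)$ has the same dimension as the image of the corresponding map for $V^*$. Thus $\dim L(V) + \dim L(V^*) = \sum_i \dim H^1(\Pi_i;V)$. The two subspaces annihilate each other by (\ref{bounds}).

(3) By irreducibility the map is injective or zero. If it were zero, then $L(\C)$ would project to zero in $H^1(\Pi_i;\C)$. By (2) it would also contain $H^1(\Pi_i;\C)$, a contradiction.
\end{proof}

\section{Nilpotent coefficient systems and a conjugacy theorem}\label{nilpotent}

\subsection{The large composition factor}

Fix $G = N \rtimes \Z$ with $N$ rational nilpotent, and let $G_m$ be the preimage of $m\Z$.

\begin{defn}
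A {\em module over $N$} is a finite-dimensional left $\cK(N)$-vector space together with a semilinear action of some $G_m$ that extends the action of $N$. We do not distinguish a module from its restriction to a smaller $G_m$. A {\em twist} of a module is its tensor product with a character $G_m \to m\Z \to \C^*$.
\end{defn}

Thus the submodules are the periodic subspaces. Dimensions are taken over $\cK(N)$.

\begin{defn}
A {\em coefficient system} is a homomorphism $\alpha: \pi_1(M) \to G$ over $\Z$, where $M$ is admissible. Let $\Sigma$ be the fiber, $g$ its genus, and $\Pi$ its group. We write $N(\alpha) = \sqrt{\alpha(\Pi)}$, and $H(\alpha)$ for the image of $H_1(\Sigma;\Q)$ in $N_{ab}$. We call $\alpha$ {\em essential} if $H(\alpha) \neq 0$; then $H(\alpha) \cong H_1(\Sigma;\Q)$.
\end{defn}

Choose the monodromy to fix a disk, and give $\Sigma$ its standard cell structure. The cellular chain complex with coefficients in $\cK(N)$ is a complex of modules
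$$\cK(N) \longrightarrow \cC(\alpha) \stackrel{\partial}{\longrightarrow} \cK(N), \qquad \cC(\alpha) = \cK(N)^{2g}.$$
The stable letter of $\pi_1(M)$ acts on $\cC(\alpha)$ by the Fox matrix of the monodromy, which is invertible over $\C N$. If $\alpha$ is essential, the middle homology $H_1(M;\Lambda)$ has dimension $2g-2$.

\begin{thrm}\label{abelian}
If $N$ is abelian and $\alpha$ is essential, then $\cC(\alpha)$ has a composition factor of dimension at least $g$.
\end{thrm}

This is proved in Section \ref{large}. We pass to nonabelian $N$ by specialization.

\begin{lem}\label{specialize}
Let $\bar{N}$ be a quotient of $N$ by a subgroup normal in $G$. To each simple module $\cS$ that occurs, up to twist, in some $\cC(\alpha)$, one can assign a list $d(\cS)$ of twist classes of simple modules over $\bar{N}$ so that
\begin{enumerate}
\item $d(\cS)$ depends only on the twist class of $\cS$ and has total dimension $\dim \cS$, and
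\item if $\bar\alpha$ is induced by $\alpha$, then the composition factors of $\cC(\bar\alpha)$ are obtained, up to twist, by applying $d$ to those of $\cC(\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction it suffices to treat $\bar{N} = N/Z$, where $Z$ is a minimal nonzero $t$-invariant subspace of the center of $N$. Choose an eigenvector $\lambda \in \Hom(Z,\C)$ of $t$. By minimality $\lambda$ is injective, so $z \mapsto e^{s\lambda(z)}$ embeds $\C Z$ in $\C[[s]]$. The order of vanishing in $s$ is a $t$-invariant discrete valuation on $\cK(Z)$ with residue field $\C$. Let $\cO_Z$ be its valuation ring and $\varpi$ a uniformizer.

The ring $\cO_Z \otimes_{\C Z} \C N$ is free over $\cO_Z$, and its reduction modulo $\varpi$ is the domain $\C\bar{N}$. So the $\varpi$-adic order is multiplicative on it and extends to a $G$-invariant discrete valuation on $\cK(N)$. The valuation ring $\cO$ contains $\C N$, has the central uniformizer $\varpi$, and has residue skew field $\cK(\bar{N})$.

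The module $\cC(\alpha)$ has the periodic lattice $\cO^{2g}$, whose reduction is $\cC(\bar\alpha)$. This lattice induces a periodic lattice $\cL$ in each composition factor $\cS$. Let $d(\cS)$ be the list of composition factors of $\cL/\varpi\cL$. Only independence of $\cL$ remains to be checked, and this is the Brauer--Nesbitt argument. Any two periodic lattices are joined by a chain of periodic lattices with steps $\varpi\cL \subset \cL' \subset \cL$. The reduction of $\cL$ is built from $\cL'/\varpi\cL$ and $\cL/\cL'$. The reduction of $\cL'$ is built from $\cL'/\varpi\cL$ and $\varpi\cL/\varpi\cL'$. The last module is a twist of $\cL/\cL'$, because $t\varpi t^{-1}/\varpi$ has residue in $\C^*$.
\end{proof}

Taking $\bar{N} = N_{ab}$, we see that for every essential $\alpha$ the module $\cC(\alpha)$ has a composition factor of dimension at least $g$. This factor occurs in $H_1(M;\Lambda)$, so it is unique and has dimension at most $2g-2$.

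\begin{defn}
We call this factor the {\em large factor} of $\alpha$ and denote it by $\cS(\alpha)$.
\end{defn}

\begin{lem}\label{detect}
If $\alpha_1$ and $\alpha_2$ are essential and $\cS(\alpha_1) \cong \cS(\alpha_2)$, then $H(\alpha_1) = H(\alpha_2)$.
\end{lem}

\begin{proof}
Otherwise these irreducible subspaces meet trivially. Specialize to $\bar{N} = N_{ab}/H(\alpha_2)$. Then $\bar\alpha_1$ is essential, and for reasons of dimension its large factor belongs to $d(\cS(\alpha_1))$. On the other hand, the stable letter acts on $\cC(\bar\alpha_2)$ by a constant matrix, which can be triangularized over $\C$. So every member of $d(\cS(\alpha_2))$ has dimension one, a contradiction.
\end{proof}

\subsection{Descent to a subgroup}

Let $B \subset N$ be normal in $G$, with $A = N/B$ abelian. If $\alpha$ is essential and $N(\alpha) \subset B$, then $\alpha$ is also an essential coefficient system in the group $G_B(\alpha) \cong B \rtimes \Z$ generated by $B$ and the image of $\alpha$. Let $\cS_B(\alpha)$ be its large factor there.

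For any ordering of $A$, an element of $\cK(N)$ has a Malcev--Neumann expansion $\sum_{a \in A} y_a$ with well-ordered support. Here $y_a \in \cK(B)\tilde{a}$, where $\tilde{a} \in N$ lifts $a$.

\begin{lem}\label{basechange}
$\cS(\alpha) \cong \cK(N) \otimes_{\cK(B)} \cS_B(\alpha)$.
\end{lem}

\begin{proof}
Call the right side $\cS'$. For reasons of dimension it has $\cS(\alpha)$ as a composition factor, so we must show that $\cS'$ is simple.

The derivation $x \mapsto \bar{x} \otimes x$ of $\C N$, where $\bar{x}$ is the image of $x$ in $A$, extends to $\nabla: \cK(N) \to A \otimes_{\Q} \cK(N)$. It acts termwise on expansions, so its kernel is $\cK(B)$. It induces a connection $\nabla: \cS' \to A \otimes \cS'$ that kills $\cS_B(\alpha)$ and is equivariant for the stable letter. For a submodule $\cE \subset \cS'$, the induced map
$$\beta_{\cE}: \cE \to A \otimes (\cS'/\cE)$$
is a homomorphism of modules, by the Leibniz rule. Its target is filtered by twists of $\cS'/\cE$.

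Suppose that $\beta_{\cE} = 0$. Then $\nabla$ kills the reduced echelon basis of $\cE$ with respect to a basis of $\cS_B(\alpha)$. So $\cE$ is defined over $\cK(B)$ and is therefore $0$ or $\cS'$.

First let $\cE$ be the largest submodule whose composition factors all have dimension less than $g$. Every simple submodule of $\cS'/\cE$ has dimension at least $g$, so $\beta_{\cE} = 0$ and $\cE = 0$. Now let $\cE$ be a simple submodule. We have just shown that $\dim \cE \geq g$, so $\dim \cS'/\cE < g$. Again $\beta_{\cE} = 0$, and $\cE = \cS'$.
\end{proof}

The next lemma is modeled on Mackey's criterion for induced representations.

\begin{lem}\label{descent}
Suppose that $A$ is nonzero and has no proper nonzero periodic subspace. Let $\alpha_1$ and $\alpha_2$ be essential, with $N(\alpha_i) \subset B$ and $\cS(\alpha_1) \cong \cS(\alpha_2)$. Then, after passing to finite cyclic covers and conjugating $\alpha_2$ by an element of $N$, we have $G_B(\alpha_1) = G_B(\alpha_2)$ and $\cS_B(\alpha_1) \cong \cS_B(\alpha_2)$.
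\end{lem}

\begin{proof}
Let $t_i$ be the image of the stable letter under $\alpha_i$. We replace both $t_i$ by a common power whenever convenient. Let $P_i$ be the matrix of $t_i$ in a basis of $\cS_B(\alpha_i)$. By Lemma \ref{basechange} the given isomorphism is a nonzero matrix $Y$ over $\cK(N)$ satisfying
\begin{equation}\label{intertwine}
Y = P_1^{-1}\,(t_1 Y t_2^{-1})\,P_2.
\end{equation}
The map $x \mapsto t_1 x t_2^{-1}$ induces an affine map $T$ of $A$ with linear part $t$. Since the $P_i$ have entries in $\cK(B)$, equation (\ref{intertwine}) carries the expansion of $Y$ for an ordering of $A$ to its expansion for the image of that ordering under $t$. It moves supports by $T$. We claim that the support of some expansion contains a fixed point of a power of $T$.

If $\dim A = 1$, then $t^2$ preserves an ordering of $A$, and $T^2$ fixes the least element of the support.

Suppose that $\dim A \geq 2$. Each injective $\xi \in \Hom(A,\R)$ orders $A$ and gives an expansion $Y^{\xi}$. Write $Y = b^{-1}Y'$, where the scalar $b$ and the matrix $Y'$ have finite support in $A$. As a formal sum, $Y^{\xi}$ depends only on which point of the support of $b$ minimizes $\xi$. So $Y^{\xi}$ is constant on each chamber of a finite arrangement of rational hyperplanes.

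Call a hyperplane a wall if it contains a common facet of two chambers with different expansions. The walls are determined by the function $\xi \mapsto Y^{\xi}$, so $t$ permutes them. There are finitely many, so a wall would give a periodic rational line in $A$. Hence there are no walls, and $Y^{\xi}$ is independent of $\xi$. Its support is well ordered by both $\xi$ and $-\xi$, so it is finite, and $T$ permutes it. This proves the claim.

Let $a$ be such a fixed point and $w \in N$ a lift. Then $w t_2 w^{-1} \in B t_1$, and the term $Y_a \neq 0$ satisfies (\ref{intertwine}) by itself. It therefore defines a nonzero homomorphism from $\cS_B(\alpha_1)$ to $w \otimes \cS_B(\alpha_2) \cong \cS_B(w\alpha_2 w^{-1})$. Both modules are simple.
\end{proof}

\begin{thrm}\label{conjugacy}
If $\alpha_1$ and $\alpha_2$ are essential and $\cS(\alpha_1) \cong \cS(\alpha_2)$, then $N(\alpha_1)$ and $N(\alpha_2)$ are conjugate in $N$.
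\end{thrm}

\begin{proof}
We use induction on $\dim N$. By Lemma \ref{detect}, $H(\alpha_1) = H(\alpha_2)$. If this subspace is all of $N_{ab}$, then $N(\alpha_1) = N = N(\alpha_2)$. Otherwise let $B$ be the preimage of a maximal proper periodic subspace of $N_{ab}$ containing it. Pass to cyclic covers so that $B$ is normal, apply Lemma \ref{descent}, and use the inductive hypothesis in $B$.
\end{proof}

\section{Review of character varieties and a rigidity criterion}\label{characters}

Let $\Sigma$ be a closed surface of genus $g \geq 3$ with group $\Pi$. Let $R$ be the complex scheme $\Hom(\Pi,SL_2)$, let $X = R /\!\!/ SL_2$, and let $X^{\circ} \subset X$ be the set of irreducible characters. We collect the known results that we need.

\begin{thrm}\label{facts}$\phantom{}$
\begin{enumerate}
\item $R$ and $X$ are normal and irreducible, and $\dim X = 6g-6$. The set $X^{\circ}$ is smooth and its complement has codimension at least two. The cup product on $H^1(\Pi;\fsl)$ defines an algebraic symplectic form $\omega$ on $X^{\circ}$ \cite{goldman, rbc, simpson}.
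\item The products of trace functions associated to isotopy classes of essential multicurves, including the empty one, form a basis of $\C[X]$ \cite{cm}.
\item $X^{\circ}$ is simply connected, and its second Betti number is one.
\item The group of algebraic automorphisms of $X$ is $H^1(\Sigma;\Z/2) \rtimes \operatorname{Out}(\Pi)$, where the first factor changes the signs of traces \cite{ms}.
\end{enumerate}
\end{thrm}

For (3), recall that $X^{\circ}$ is homeomorphic to the smooth variety of stable $SL_2$-Higgs bundles \cite{hitchin, simpson}. Outside a subset of codimension at least two, this is the cotangent bundle of the moduli space of stable bundles with trivial determinant \cite[Theorem II.6]{faltings}. That moduli space is simply connected and its second homotopy group has rank one \cite{du}.

The following lemma is analogous to a theorem of S. Cantat and F. Loray on cubic surfaces \cite{cl}.

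\begin{lem}\label{hypersurface}
A pseudo-Anosov map $f$ has no nonconstant periodic function in $\C[X]$ and no nonempty invariant hypersurface in $X$.
\end{lem}

\begin{proof}
The first statement follows from Theorem \ref{facts}(2), since $f$ has no nonempty periodic multicurve.

Let $D$ be a hypersurface. We show that a multiple of $D$ is principal. For standard generators $a_i, b_i$ of $\Pi$, send $a_1$ to $\left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$ and $b_1$ to the identity. For $i \geq 2$ send $a_i$ and $b_i$ to diagonal matrices with first entries $u_i$ and $v_i$. This maps a dense open subset of $(\C^*)^{2g-2}$ to $X^{\circ}$, and $\omega$ pulls back to a nonzero multiple of $\sum d\log u_i \wedge d\log v_i$. That form is not exact on any dense Zariski open set, as one sees by integrating over a torus. In particular $[\omega]$ spans $H^2(X^{\circ};\C)$. The pullback of the line bundle of $D$ is trivial on a dense Zariski open set, so the class of $D$ in $H^2(X^{\circ};\C)$ is zero.

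A smooth projective compactification of $X^{\circ}$ is simply connected, so its Picard group injects into its second cohomology. The classes that vanish on $X^{\circ}$ are spanned by the boundary divisors. Hence a multiple of $D$ is the divisor of a function $Q$, which is regular on $X$ by normality.

If $D$ is invariant, then $f^*Q/Q$ is a unit, and it is constant because $X^{\circ}$ is simply connected. So $f$ permutes the finitely many multicurves that occur in $Q$. Thus $Q$ is constant and $D$ is empty.
\end{proof}

Now let $\Pi_1$ and $\Pi_2$ be the groups of two closed oriented surfaces of genus $g \geq 3$, with homomorphisms to a group $\G$. {\em In the next proposition $\G$ is arbitrary.} Let $\cA$ be a local domain over $\C$ with residue field $\C$ and fraction field $\F$. Let $\rho: \G \to SL_2(\cA)$ be trivial modulo the maximal ideal, and let $\G$ act on $\fsl(\F)$ by conjugation through $\rho$.

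\begin{prop}\label{criterion}
Suppose that
\begin{enumerate}
\item the map $\C[R_1] \to \cA$ defined by $\rho|_{\Pi_1}$ is injective, and $\rho|_{\Pi_2}$ is absolutely irreducible over $\F$,
\item the image $L$ of $H^1(\G;\fsl(\F))$ in $H^1(\Pi_1;\fsl(\F)) \oplus H^1(\Pi_2;\fsl(\F))$ is isotropic for $\omega_1 + \omega_2$, and
\item there are mapping classes $f_1$ and $f_2$, with $f_1$ pseudo-Anosov, and a $\C$-automorphism $\sigma$ of $\cA$ such that $\sigma(\tr\rho(x)) = \tr\rho(f_i(x))$ for $x \in \Pi_i$.
\end{enumerate}
Then there is an isomorphism $h: \Pi_2 \to \Pi_1$, unique up to conjugation, with $\tr\rho(h(x)) = \tr\rho(x)$ for all $x \in \Pi_2$. It reverses orientation, and $h f_2 h^{-1} = f_1$ in $\operatorname{Out}(\Pi_1)$.
\end{prop}

\begin{proof}
A $\C$-derivation $\delta$ of $\F$ gives a cocycle $c_{\delta}(x) = \delta(\rho(x))\rho(x)^{-1}$ on $\G$. Every cocycle on $\Pi_1$ corresponds to a derivation $\C[R_1] \to \F$, which extends to $\F$ by (1). So the classes of the $c_{\delta}$ map onto the first summand in (2). Both summands are symplectic of dimension $6g-6$. Since $L$ is isotropic, it consists of these classes and is the graph of an isomorphism between the summands.

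An absolutely irreducible representation over $\F[\epsilon]/(\epsilon^2)$ is determined by its character. So $c_{\delta}$ is a coboundary on $\Pi_i$ exactly when $\delta$ kills the field $k_i \subset \F$ generated over $\C$ by the traces of $\rho(\Pi_i)$. Thus $k_1$ and $k_2$ are killed by the same derivations, and so have the same algebraic closure in $\F$. It follows that $k_2$ has transcendence degree $6g-6$, that $k_i = \C(X_i)$, and that the compositum $k_1k_2$ is finite over $k_1$.

The automorphism $\sigma$ acts on the normalization of $X_1$ in $k_1k_2$, covering $f_1$. The branch divisor is invariant, so it is empty by Lemma \ref{hypersurface}. By purity of the branch locus, the normalization is a connected covering space over $X_1^{\circ}$. It has degree one by Theorem \ref{facts}(3). Hence $k_2 \subset k_1$.

The finitely many prime divisors of $X_1$ along which some element of $\C[X_2]$ has a pole also form an invariant hypersurface. So there are none, and $\C[X_2] \subset \C[X_1]$. In particular $f_2$ has no nonconstant periodic function, so it has no periodic multicurve and is pseudo-Anosov. Exchanging the roles of the two surfaces gives $\C[X_2] = \C[X_1]$.

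By Theorem \ref{facts}(4) there is an isomorphism $h$, unique up to conjugation, with $\tr\rho(x) = \pm\tr\rho(h(x))$. All traces are $2$ modulo the maximal ideal, so all signs are positive. Uniqueness and (3) give $hf_2h^{-1} = f_1$. Finally, $\rho|_{\Pi_2}$ is conjugate to $\rho \circ h$, so $\omega_2(c_{\delta},c_{\delta'}) = \deg(h)\,\omega_1(c_{\delta},c_{\delta'})$ for all $\delta$ and $\delta'$. By (2), $\deg(h) = -1$.
\end{proof}

\section{Acyclic fillings and concordance}\label{rigidity}

\subsection{Extending representations over a filling}

Let $(W,\phi)$ be an acyclic filling, numbered so that $g = g_1$ is the largest genus. The group $\G$ may have more generators and relations than $\Pi_1$ even at the level of homology, so Stallings' theorem does not provide representations of $\G$. Theorem \ref{conjugacy} takes its place.

Let $N_k$ be the rational Malcev completion of the class $k$ nilpotent quotient of $\G$. It is finite-dimensional because $H_1(\G;\Q)$ is. The map $\pi \to N_k \rtimes \Z$ gives coefficient systems $\alpha_i$ on the $M_i$, and they are essential by Proposition \ref{duality}(3).

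\begin{prop}\label{partner}
We have $n \geq 2$, and after renumbering $M_2, \ldots, M_n$, the subgroups $N_k(\alpha_1)$ and $N_k(\alpha_2)$ are conjugate in $N_k$ for every $k$. In particular $f_1$ and $f_2$ have the same characteristic polynomial.
\end{prop}

\begin{proof}
Fix $k$. The $\Lambda$-module $H_1(M_1;\Lambda)$ has a $\Lambda$-composition factor whose restriction to some $G_m$ involves $\cS(\alpha_1)$. This factor has more than half the total dimension, so it occurs once and is self-dual. By Proposition \ref{duality}(1), a self-dual simple module occurs an even number of times in $\bigoplus_i H_1(M_i;\Lambda)$. Hence $\cS(\alpha_1)$ occurs in $H_1(M_j;\Lambda)$ for some $j \neq 1$. Its dimension is at least $g \geq g_j$, so it is $\cS(\alpha_j)$, and Theorem \ref{conjugacy} applies. One value of $j$ works for infinitely many $k$, and therefore for all $k$. The last statement is the case $k=1$.
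\end{proof}

\begin{lem}\label{extend}
Let $V$ be as in Proposition \ref{duality}(2). Every cocycle $\Pi_1 \to V$ extends to a cocycle on $\G$ that is a coboundary on each $\Pi_i$ with $i \geq 3$.
\end{lem}

\begin{proof}
A class in $H^1(\G;V)$ is an extension of $\C$ by $V$. This extension is unipotent, so it factors through some $N_k$. The class vanishes on $\Pi_i$ exactly when $N_k(\alpha_i)$ fixes a lift of $1 \in \C$. By Proposition \ref{partner}, it vanishes on $\Pi_1$ if and only if it vanishes on $\Pi_2$. The same holds for $V^*$.

So the projection of $L(V^*)$ to the first two summands has dimension at most that of $H^1(\Pi_2;V^*)$. Its annihilator in $H^1(\Pi_1;V) \oplus H^1(\Pi_2;V)$ therefore has dimension at least that of $H^1(\Pi_1;V)$. This annihilator lies in $L(V)$ by Proposition \ref{duality}(2), so it injects into $H^1(\Pi_1;V)$. It therefore maps onto $H^1(\Pi_1;V)$. Coboundaries always extend, so the statement for cocycles follows.
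\end{proof}

Let $\hat\cA$ be the completed local ring of $\Hom(\G,SL_2)$ at the trivial representation, with maximal ideal $\fm$ and universal representation $\rho$. It is Noetherian because $\fm/\fm^2$ is finite-dimensional. Let $t$ be the stable letter of $\pi_1(M_1)$. It induces an automorphism $\sigma$ of $\hat\cA$ with $\sigma(\rho(x)) = \rho(txt^{-1})$.

Let $Q$ be a finitely generated $\hat\cA$-module with a $\sigma^m$-semilinear automorphism. Then each $\fsl \otimes Q/\fm^rQ$ is a representation of $\phi^{-1}(m\Z)$ on which $\G$ acts unipotently. An inverse sequence of nonempty finite-dimensional affine spaces has nonempty limit. Hence {\em Lemma \ref{extend} also holds for $V = \fsl \otimes Q$.}

\begin{lem}\label{dominant}
The map $\C[R_1] \to \hat\cA$ is injective.
\end{lem}

\begin{proof}
Let $\Omega$ be the module of K\"ahler differentials of $\C[R_1]$, and take $Q = \Omega \otimes_{\C[R_1]} \hat\cA$. Cocycles on $\Pi_1$ and on $\G$ with values in $\fsl \otimes Q$ are the same as derivations of $\C[R_1]$ and of $\hat\cA$ with values in $Q$. So the universal derivation extends to a derivation $D: \hat\cA \to Q$.

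Let $\gamma: \C[R_1] \to \C[[s]]$ be a formal arc through the trivial representation, and put
$$\cB = \hat\cA[[s]] \big/ \big(u - \gamma(u) : u \in \C[R_1]\big).$$
The ideal lies in the maximal ideal, so $\cB \neq 0$. Compose $D$ with the map $Q \to \cB$ that sends $du$ to $\frac{d}{ds}\gamma(u)$. Extend the result to a continuous derivation $\hat\cA[[s]] \to \cB$ sending $s$ to $1$. This derivation kills each $u - \gamma(u)$, so it descends to $\cB$. Differentiating a relation $s^r = 0$ a total of $r$ times would give $1 = 0$. So $s$ is not nilpotent in $\cB$, and $\C[[s]] \to \cB$ is injective.

It follows that an element of the kernel of $\C[R_1] \to \hat\cA$ vanishes on every formal arc through the trivial representation. As $R_1$ is reduced and irreducible, that element is zero.
\end{proof}

\subsection{Homology cobordism and fibered knots}

\begin{proof}[Proof of Theorem \ref{main}]
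Since $\C[R_1]$ is a domain, Lemma \ref{dominant} gives a minimal prime $\mathfrak{q}$ of $\hat\cA$ such that $\C[R_1]$ injects into $\cA = \hat\cA/\mathfrak{q}$. Some power $\sigma^m$ preserves $\mathfrak{q}$. We check the hypotheses of Proposition \ref{criterion} for $\rho: \G \to SL_2(\cA)$. Hypothesis (3) holds for $\sigma^m$, $f_1^m$, and $f_2^m$, since the two stable letters differ by an element of $\G$.

If $\rho|_{\Pi_2}$ were not absolutely irreducible, then $\rho(\Pi_2)$ would be metabelian. Modulo each power of the maximal ideal, $\rho$ factors through some $N_k$, and the rational closure of a metabelian group is metabelian. By Proposition \ref{partner}, $\rho(\Pi_1)$ would be metabelian too. This contradicts the injectivity of $\C[R_1] \to \cA$, so (1) holds.

Let $L' \subset L$ come from the classes in $H^1(\G;\fsl(\F))$ that vanish on $\Pi_i$ for all $i \geq 3$. Apply Lemma \ref{extend} with $Q = \cA$ and clear denominators. This shows that $L'$ maps onto $H^1(\Pi_1;\fsl(\F))$, so $\dim L' \geq 6g-6$. By (\ref{bounds}), $L'$ is orthogonal to $L$ in a symplectic space of dimension $12g-12$. Hence $L = L'$ is isotropic, which is (2).

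We obtain an orientation-reversing homeomorphism $h: \Sigma_2 \to \Sigma_1$ such that $f' = hf_2h^{-1}$ satisfies $(f')^m = f_1^m$ in the mapping class group. We claim that $f' = f_1$. On $H_1(\Sigma_1;\Q)$ both maps lie in the centralizer of $f_1^m$, which is a field. There they are roots of the same totally irreducible polynomial, and their quotient is a root of unity. So they agree on homology.

The mapping class $f'f_1^{-1}$ centralizes $f_1^m$, so one of its positive powers is a power of $f_1$ \cite[Lemma 8.13]{ivanov}. That power is trivial on homology, while $f_1$ has infinite order on homology. So $f'f_1^{-1}$ has finite order. The Torelli group is torsion-free, and the claim follows.

Thus $h$ defines an orientation-reversing homeomorphism $M_2 \to M_1$ over $S^1$. Glue these two boundary components of $W$ together. By a Mayer--Vietoris sequence the result is an acyclic filling of $M_3, \ldots, M_n$, and we finish by induction.
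\end{proof}

\begin{proof}[Proof of Theorem \ref{cobordism}]
Let $W$ be a homology cobordism between admissible manifolds $M$ and $M'$. All three have first Betti number one. After reversing the direction of one fibration if necessary, a generator $\phi$ of $H^1(W)$ restricts to both fibration classes. A finite free complex over $\Q[t^{\pm1}]$ that is acyclic at $t=1$ is acyclic over $\Q(t)$. So $H_*(W;\Q(t)) \cong H_*(M;\Q(t)) = 0$, and $(W,\phi)$ is an acyclic filling of $M$ and $-M'$. Apply Theorem \ref{main}. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
(i) Each $M_{K_i}$ is admissible. Glue the manifolds $M_{K_i} \times I$ together along solid torus neighborhoods of meridians in their top boundaries. This gives the standard cobordism from $\coprod M_{K_i}$ to zero surgery on the connected sum \cite[Section 4]{cot2}. Cap it off with the exterior of a slice disk, which is a homology circle. Let $\phi$ send the meridians to $1$. Every piece and every gluing region is acyclic over $\Q(t)$, so we have an acyclic filling and Theorem \ref{main} applies.

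(ii) By the Fox--Milnor condition, the irreducible symmetric polynomial $\Delta_{K_1}$ divides $\Delta_K$. The bound on the genus makes the two polynomials equal. Apply (i) to $K \# -K_1$.
\end{proof}

\subsection{Closed braids in aspherical manifolds}

Here the infinite cyclic cover of the concordance exterior is a homology product, so Section \ref{nilpotent} is not needed. We pass to a branched cover in order to obtain closed surfaces.

\begin{proof}[Proof of Theorem \ref{braids}]
Let $C$ be the concordance. Let $\pi_J$, $\pi_K$, and $\pi_C$ be the groups of the exteriors, based on the boundary of a tubular neighborhood of $C$, with common meridian $\mu$. Let $F_J$, $F_K$, and $F_C$ be the kernels of their maps to $\Z$. The first two are the groups of the punctured fibers.

By a Mayer--Vietoris argument, as in \cite[Section 2]{heck}, the inclusions of the knot exteriors into the exterior of $C$ induce isomorphisms on homology with $\Z[t^{\pm1}]$ coefficients. Fix an odd prime $p$. By Stallings' theorem \cite{stallings}, $F_J$, $F_K$, and $F_C$ have the same mod $p$ lower central quotients. Let $P$ be their inverse limit, and let $\hat\pi$ be the extension of $\Z$ by $P$ induced from $\pi_C$. It contains both $\pi_J$ and $\pi_K$.

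Choose a term $U$ of the mod $p$ lower central series of $P$ with $\mu \notin U$, and let $e$ be the order of $\mu$ in $P/U$. Let $Q_J$ and $Q_K$ be the quotients of $\pi_J$ and $\pi_K$ by the normal closures of $\mu^e$. Both map onto $\hat\pi/U$. The kernels $\Pi_1$ and $\Pi_2$ are the groups of closed surfaces that cover the fiber $\Sigma$ of $M$, with branching of order $e$ over every puncture. By the Riemann--Hurwitz formula these surfaces have the same genus, which is at least three. The monodromy of the exterior of $J$ is pseudo-Anosov. Since every puncture is a branch point, it lifts to a pseudo-Anosov map of the first closed surface.

Let $\G$ be the quotient of $U$ by the closed subgroup generated by the $\hat\pi$-conjugates of $\mu^e$. It is the pro-$p$ completion of both $\Pi_1$ and $\Pi_2$. The corresponding cover of $\Sigma \times \R \times I$, branched along the preimage of $C$, is the infinite cyclic cover of a compact branched cover of $M \times I$, and its group maps to $\G$. As in (\ref{bounds}), the two surfaces therefore have the same class in the second homology of the discrete group $\G$.

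Let $\cB$ be an Artin local $\Q_p$-algebra with residue field $\Q_p$. The kernel of $SL_2(\cB) \to SL_2(\Q_p)$ is a unipotent $p$-adic group, so a representation of $\Pi_i$ in it extends uniquely to a continuous representation of $\G$. Hence the completed local rings of $\Hom(\Pi_1,SL_2)$ and $\Hom(\Pi_2,SL_2)$ at the trivial representation, over $\Q_p$, coincide. This ring carries a universal representation $\rho$ of $\G$ and a compatible action of $\hat\pi$. Extend scalars along an embedding $\Q_p \subset \C$ and complete. The resulting ring $\cA$ is a domain, being the completion of a local ring of a normal variety.

With the orientation of one surface reversed, all the hypotheses of Proposition \ref{criterion} hold. So for the original orientations there is an orientation-preserving isomorphism $h: \Pi_2 \to \Pi_1$ that preserves the traces of $\rho$. By its uniqueness, $h$ intertwines the two outer actions of $\hat\pi/U$. The $\Pi_i$ have trivial center, so $h$ extends to an isomorphism $Q_K \to Q_J$ over $\hat\pi/U$.

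This isomorphism restricts to an isomorphism of the orbifold groups of the two fibers, intertwining the monodromies. Such an isomorphism is induced by a homeomorphism of marked surfaces, unique up to isotopy \cite{mh}. We obtain an orientation-preserving homeomorphism $\theta$ of $M$ over $S^1$ with $\theta(K) = J$.

Suppose now that $\Sigma$ has genus at least two. The universal deformation of the trivial representation of $\pi_1(\Sigma)$ pulls back to a specialization of $\rho$, and $\Hom(\pi_1(\Sigma),SL_2)$ is irreducible \cite{rbc}. So $x$ and $\theta_*(x)$ have the same trace function for all $x$ in a subgroup of finite index of $\pi_1(\Sigma)$. Hence $\theta|_{\Sigma}$ preserves all hyperbolic lengths and has finite order as a mapping class. It acts trivially on $H_1(\Sigma;\Z/p)$, which is a quotient of $P/U$, so it is isotopic to the identity. As $\pi_1(\Sigma)$ has trivial center, $\theta$ induces an inner automorphism of $\pi_1(M)$. By Waldhausen's theorem \cite{waldhausen}, $\theta$ is isotopic to the identity.
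\end{proof}

\section{Construction of the large factor}\label{large}

We now prove Theorem \ref{abelian}. Let $N$ be abelian and $\alpha$ essential. Put $H = H_1(\Sigma;\Z)$ and identify $H_{\Q} = H \otimes \Q$ with $H(\alpha) \subset N$. The module $\Ker\partial \subset \cC(\alpha)$ has dimension $2g-1$ and is defined over the fraction field of $\C H$. Call a flag in $\Ker\partial$, from $0$ to $\Ker\partial$, {\em fine} if each successive quotient has dimension less than $g$. We must show that there is no periodic fine flag.

\begin{lem}\label{flag}
If there is a periodic fine flag over $\cK(N)$, then there is one over $k = \cK(H_{\Q})$.
\end{lem}

\begin{proof}
By the Pl\"ucker and Segre embeddings, the flag corresponds to a periodic line $\ell \subset \cK(N) \otimes_k \mathcal{P}$, where $\mathcal{P}$ is a tensor product of exterior powers of $\Ker\partial$ over $k$. Put $A = N/H_{\Q}$. The subring of $\cK(N)$ generated by $k$ and $N$ is isomorphic to the group ring $k[A]$. It is a union of Laurent polynomial rings and is free over each of them. So $\ell$ has a generator $y = \sum_a y_a a$, with $y_a \in \mathcal{P}$, whose coordinates are coprime, and $y$ is unique up to a monomial factor.

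A power of the stable letter thus multiplies $y$ by a monomial, and so permutes the finitely many lines $ky_a$. Let $a$ be the least point of the support for some ordering of $A$. Then $y_a$ satisfies every homogeneous equation over $k$ that $y$ satisfies. So it defines a periodic flag of the same type.
\end{proof}

For $r \geq 1$, let $T_r$ be the algebraic torus $\Hom(\frac1r H,\C^*)$. The monodromy $f$ acts on it.

\begin{lem}\label{finite}
A proper Zariski closed periodic subset of $T_r$ is finite.
\end{lem}

\begin{proof}
Take an irreducible component, of dimension $d < 2g$. By the theorem of Bieri and Groves \cite{bg}, its tropicalization in $H^1(\Sigma;\R)$ is a nonempty finite union of $d$-dimensional rational polyhedral cones. A power of $f$ permutes their linear spans, so there is a periodic rational subspace of dimension $d$. Total irreducibility gives $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
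Suppose that there is a periodic fine flag. By Lemma \ref{flag} we may take it to be defined over the function field of some $T_r$. It is then a rational map from $T_r$ to a variety of flags in $\C^{2g}$. The Fox matrix is invertible at every point of $T_r$, so the indeterminacy locus of this map is periodic. It is finite by Lemma \ref{finite}.

Let $\chi_1, \ldots, \chi_{2g}$ be the functions on $T_r$ given by the standard basis of $H$. The $z_j = \chi_j - 1$ are local coordinates at the identity, and $\partial(v) = \sum_j v_j z_j$. Let $S \cong S^{4g-1}$ be a small sphere $\sum |z_j|^2 = \epsilon$ that misses the indeterminacy locus. Over $S$, $\Ker\partial$ is a vector bundle $E$ of rank $2g-1$. It is the conjugate of the bundle of complex tangencies to $S$, so $TS \cong E \oplus \R$ as real bundles.

The flag splits $E$ as a sum of complex bundles of rank at most $g-1$. Over a sphere, the clutching map of a sum is homotopic to the pointwise product of the clutching maps of the summands, each regarded as a map to $U(g-1)$. So $E \cong E' \oplus \C^{g}$, and $S^{4g-1}$ has $2g+1$ linearly independent vector fields.

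By Adams' theorem \cite{adams}, the maximal number of such fields is $3$ for $g=3$ and $8$ for $g=4$. For $g \geq 5$ it is at most $2\log_2(4g)+1 < 2g+1$. This is a contradiction.
\end{proof}

\end{document}
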